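\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Entropy and Spectrum of Infinite Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an ergodic infinite measure preserving transformation of
positive Krengel entropy has a Lebesgue component of infinite
multiplicity, and that completely positive Krengel entropy implies
countable Lebesgue spectrum. We also construct a power weakly mixing
transformation with completely positive Krengel entropy and zero Parry
entropy, so these two entropies are different.
\end{abstract}

\section{Introduction}

For finite measure preserving transformations, entropy governs the
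strong end of the mixing hierarchy. By the theorem of Rokhlin and Sinai
\cite{rs}, positive entropy produces a strictly increasing sequence of
$\sigma$-algebras, and from this sequence one obtains a Lebesgue
component of infinite multiplicity; if every nontrivial factor has
positive entropy, the whole spectrum is countable Lebesgue. In infinite
measure the weak end of the hierarchy breaks up into many conditions
\cite{kp}, \cite{alw}. Day, Grivna, McCartney and Silva \cite{dgms}
called $T$ {\bf power weakly mixing} if
$T^{k_1}\times\cdots\times T^{k_r}$ is ergodic for all nonzero integers
$k_1,\ldots,k_r$, and found a rank one example, which has zero entropy.

At the strong end there are three competing notions. Let $T$ be an
invertible ergodic transformation preserving an infinite nonatomic
$\sigma$-finite measure $\mu$ on a standard Borel space $X$. Its
{\bf Krengel entropy} \cite{kr} is $\mu(A)h(T_A)$, where
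$0<\mu(A)<\infty$ and $T_A$ is the induced transformation with the
normalized measure $\mu_A$; this does not depend on $A$. Its
{\bf Parry entropy} \cite{pa} is the supremum of
$H(\cF\mid T^{-1}\cF)$ over the $\sigma$-finite sub-$\sigma$-algebras
$\cF$ with $T^{-1}\cF\subset\cF$. Its {\bf Poisson entropy} is the
entropy of its Poisson suspension. The three agree when $T$ is
quasi-finite, that is, when some return time partition has finite
entropy, and their relative versions over a $\sigma$-finite factor
always agree \cite{jmrr} (see also \cite{dr}). Not every $T$ is
quasi-finite \cite{ap}, and Janvresse and de la Rue \cite{jr} showed that
Poisson entropy can be positive when the other two vanish. Parry's
entropy is at most Krengel's, and the question of their equality, which
goes back to \cite{pa}, has remained open (see \cite{jmrr}, \cite{ds}).
A spectral criterion for zero Poisson entropy is given in \cite{jmrr},
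and it applies to Krengel entropy in the quasi-finite case. In general,
as far as we know, it had not been decided even whether singular
spectrum forces zero Krengel entropy.

In this paper we determine how much of the Rokhlin--Sinai theorem holds
for Krengel entropy. By a {\bf factor} we mean an invariant
$\sigma$-finite sub-$\sigma$-algebra, and $T$ has {\bf completely
positive entropy} if each of its factors has positive Krengel entropy.
The spectral half of the theorem is true with no finiteness assumption.
Positive Krengel entropy implies that Lebesgue measure occurs in the
spectrum with infinite multiplicity (Theorem~\ref{mult}), the functions
with singular spectral measure generate a factor of zero Krengel entropy
(Theorem~\ref{sing}), and completely positive entropy implies countable
Lebesgue spectrum (Theorem~\ref{cpe}). The other half is false. There is
a power weakly mixing $T$ of Krengel entropy $\log 2$ such that, for
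{\it every} set of finite positive measure, the past visits of a point
to that set determine the point, and so do its future visits
(Theorem~\ref{example}). This $T$ has completely positive entropy and
zero Parry entropy, which answers Parry's question. It has no increasing
$\sigma$-algebras and no proper factors, so neither the classical
argument nor its relative version can prove the spectral theorems. Our
proofs count words instead.

In section 2 we establish the counting lemmas, in section 3 we apply
them to the spectrum, and in section 4 we construct the example. Standard
facts of infinite ergodic theory, including Hopf's ratio ergodic
theorem, may be found in \cite{aa}.

\section{Counting Properties}

In this section we show that a finite set which correlates with a
bounded operator splits into pieces having few possible shapes, and that
a union of translates of such pieces can spell few words. The first part
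uses the method of containers, which originates with Kleitman and
Winston \cite{kw}, together with a form of the sublinear expanders of
Koml\'os and Szemer\'edi \cite{ks}. The second part is a variant of the
counting by trees of the regions of deformed braid arrangements
\cite{st}. No results from these papers are needed. We will often use
that, for real $0<t\le N$,
\begin{equation}\label{binom}
\mbox{a set of size $\le N$ has at most $(eN/t)^t$ subsets of size
$\le t$.}
\end{equation}

Let $G$ be a countable set. A {\bf kernel} on $G$ is a real symmetric
matrix $K$ of norm at most $1$ as an operator on $\ell^2(G)$. For finite
$U,V\subset G$ write $K(U,V)=\sum_{u\in U,v\in V}K(u,v)$. Then
$$
|K(U,V)|\le\sqrt{|U||V|}\qquad\mbox{and}\qquad \sum_{v\in G}K(u,v)^2\le1.
$$
Given $0<\ve<1$, a finite nonempty set $S\subset G$ is an
{\bf $\ve$-cluster} if
$$
K(U,S\setminus U)\ge\ve|U|^{9/10}
\quad\mbox{for all $U\subset S$ with $0<|U|\le|S|/2$.}
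$$
In particular every singleton is an $\ve$-cluster.

\begin{lem}\label{split}
Every finite set $Y\subset G$ has a partition into $\ve$-clusters $S$
such that $\sum_S K(S,S)\ge K(Y,Y)-30\ve|Y|$.
\end{lem}

\begin{proof}
Start with the trivial partition. As long as some piece $S$ is not an
$\ve$-cluster, split it into $U$ and $S\setminus U$, where $U$ violates
the definition. This lowers the sum by at most $2\ve|U|^{9/10}$, which
we account for by charging $2\ve|U|^{-1/10}$ to each point of $U$. The
successive sets $U$ that charge a given point shrink by a factor of at
least two. So its total charge is at most
$2\ve\sum_{j\ge0}2^{-j/10}<30\ve$.
\end{proof}

\begin{lem}\label{container}{\bf (Container Lemma)}
For each $0<\ve<1$ there is an integer $m_0=m_0(\ve)$ with the following
property. For every kernel on $G$, every $o\in G$, and all integers
$k\ge1$ and $m\ge m_0$, there is a family of at most
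$\exp(90k/\sqrt m)$ subsets of $G$, each of size at most
$ke^{\sqrt m}$, such that every $\ve$-cluster of size $k$ containing $o$
lies in a member of the family.
\end{lem}

\begin{proof}
Put $r=\lceil40\ve^{-2}m^{2/5}\rceil$, and take $m_0\ge5$ so large that
for $m\ge m_0$,
$$
\frac{\ve}{2}m^{-1/5}-2m^{-2}\ge\frac1m,\qquad
100\,m^{12}(1+m^8)^{2r}\le e^{\sqrt m}.
$$
Call $u$ and $v$ neighbors if $|K(u,v)|\ge m^{-4}$. A point has at most
$m^8$ neighbors. So the set $N_r(E)$ of points within $r$ steps of $E$
has size at most $(1+m^8)^r|E|$. Let $K'$ be obtained from $K$ by
replacing each entry of modulus at least $m^{-4}$ with $0$. The absolute
row sums of the symmetric matrix $K-K'$ are at most $m^4$, and hence
$\|K'\|\le2m^4$.

Let $S$ be an $\ve$-cluster of size $k$. Call $y\in S$ {\bf loaded} if
$K'(y,S)\ge1/m$. We claim that for every $s\in S$,
\begin{equation}\label{alt}
\mbox{$S\cap N_r(\{s\})$ has a loaded point or more than
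$\min(m^2,k/2)$ points.}
\end{equation}
Suppose not. Let $U_0=\{s\}$, and let $U_{i+1}$ consist of $U_i$ and its
neighbors in $S$. Fix $i<r$ and write $u=|U_i|$ and
$n=|U_{i+1}\setminus U_i|$, so that $u\le\min(m^2,k/2)$. If
$n<\ve^2u^{4/5}/4$, then
$K(U_i,U_{i+1}\setminus U_i)\le\sqrt{un}<\ve u^{9/10}/2$, and since $S$
is a cluster,
$$
K'(U_i,S\setminus U_{i+1})=K(U_i,S\setminus U_{i+1})\ge\ve u^{9/10}/2 .
$$
Also $|K'(U_i,U_{i+1})|\le2u^2m^{-4}$. The average of $K'(y,S)$ over
$y\in U_i$ is then at least $\ve u^{-1/10}/2-2um^{-4}\ge1/m$, which gives
a loaded point. Therefore $n\ge\ve^2u^{4/5}/4$, and by the mean value
theorem $|U_{i+1}|^{1/5}\ge|U_i|^{1/5}+\ve^2/40$. After $r$ steps
$|U_r|>m^2$, a contradiction. This proves (\ref{alt}).

Suppose first that $k\le2m^2$. Then $K'(y,S)\le km^{-4}<1/m$, so no
point is loaded. By (\ref{alt}), any two of the sets
$S\cap N_r(\{s\})$ intersect. If $o\in S$, it follows that
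$S\subset N_{2r}(\{o\})$, and this single set is the required family.

Now suppose $k>2m^2$. For a finite set $F\subset G$ define
$$
\Gamma(F)=F\cup\Big\{y\in G:K'(y,F)\ge\frac1{2m^2}\Big\}\cup
\Big\{y\in G:\sum_{v\in F}K'(y,v)^2\ge\frac1{2m^5}\Big\}.
$$
The second set has at most $4m^4\|K'\|^2|F|$ elements and the third has
at most $2m^5|F|$, so $|\Gamma(F)|\le19m^{12}|F|$.

Choose $F\subset S$ at random, including each point independently with
probability $1/m$. Let $y$ be loaded and put
$w=\sum_{v\in S}K'(y,v)^2$. If $w\le m^{-4}$, then $K'(y,F)$ has mean at
least $m^{-2}$ and variance at most $m^{-5}$. If $w>m^{-4}$, then
$\sum_{v\in F}K'(y,v)^2$ has mean $w/m>m^{-5}$ and variance at most
$m^{-9}w$. In either case Chebyshev's inequality shows that
$y\notin\Gamma(F)$ with probability at most $4/m$. Also, $F$ misses a
given subset of $S$ of size more than $m^2$ with probability at most
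$e^{-m}\le4/m$. By (\ref{alt}), the set $E=S\setminus N_r(\Gamma(F))$ has
expected size at most $4k/m$. Thus there are $E,F\subset S$ with
$$
|E|+|F|\le 5k/m,\qquad S\subset E\cup N_r(\Gamma(F)).
$$
The set on the right depends only on $E$ and $F$, and has size at most
$ke^{\sqrt m}$ by the choice of $m_0$.

Let $c_m$ be the least size of a family as in the statement, with $k$
and $o$ fixed. We have seen that $c_m\le1$ when $k\le2m^2$. Otherwise
$E$ and $F$ lie in one of the $c_{2m}$ sets of the family for $2m$, and
(\ref{binom}) gives
$$
c_m\le c_{2m}\big(me^{\sqrt{2m}}\big)^{10k/m}\le
c_{2m}\exp(25k/\sqrt m).
$$
Iterating this bound, and using $25\sum_{j\ge0}2^{-j/2}<90$, completes
the proof.
\end{proof}

Applying (\ref{binom}) inside each container, with $m=m_0$ for the first
statement, we obtain the two bounds that will be used.

\begin{lem}\label{shapes}
Fix a kernel on $G$, a point $o\in G$ and $k\ge1$.

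{\rm i)} At most $C^k$ $\ve$-clusters of size $k$ contain $o$, where
$C$ depends only on $\ve$.

{\rm ii)} If $m\ge m_0(\ve)$, these clusters have altogether at most
$\exp(100k/\sqrt m)$ different subsets of size at most $2k/m$.
\end{lem}

Now let $\mathcal A$ be a finite alphabet. A {\bf pattern} is a finite
nonempty subset of $\Z\times\mathcal A$ whose points have distinct first
coordinates, called {\bf times}. Its {\bf word} is the list of its
letters in the order of their times. Patterns are translated in the
first coordinate. We say that a tuple of patterns
$(\theta_1,\ldots,\theta_n)$ {\bf spells} a word if some translates of
$\theta_1,\ldots,\theta_n$ occupy disjoint sets of times and their union
has that word. The point of the next lemma is that its bound does not
involve the gaps in the patterns.

\begin{lem}\label{slide}{\bf (Sliding Lemma)}
Let $\cT$ be a finite set of $n$-tuples of patterns, closed under
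permutations, with $|\theta_1|+\cdots+|\theta_n|=M$ for each tuple. Then
the members of $\cT$ spell at most $(3M/n)^{2n}|\cT|$ words.
\end{lem}

\begin{proof}
Given such a word, choose a tuple and translates that spell it, with all
times positive and with the sum of all times as small as possible. Call
a translate supported if it has a point at time $1$, or, recursively, a
point that comes one unit of time after a point of a supported
translate. If some translates were not supported, we could move all of
them back by one unit without changing the order of the $M$ points or
losing positivity. So all of them are supported.

Record the tuple and, for each $i$, the point of $\theta_i$ through
which it became supported, together with the point on which it rests (or
the fact that it is at time $1$). This record determines all the
translates, and hence the word. The number of possible records is at
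most $|\cT|(M/n)^n(M+1)^n$, since $\prod_i|\theta_i|\le(M/n)^n$.
Permuting the indices gives $n!$ different records for the same word,
because the translates are nonempty and disjoint. Finally,
$(M/n)^n(M+1)^n/n!\le(2eM^2/n^2)^n\le(3M/n)^{2n}$.
\end{proof}

We note that $(3M/n)^{2n}$ increases with $n$ for $n\le M$, and so is at
most $9^M$.

\section{Lebesgue Spectrum}

In this section $T$ is any invertible ergodic infinite measure
preserving transformation, $Uf=f\circ T$ on $L^2(\mu)$, and $\lambda$ is
normalized Lebesgue measure on the circle. We use Sinai's theorem
\cite{si}: an ergodic transformation of a probability space with entropy
at least $\log b$ has a partition into $b$ sets of equal measure whose
iterates are independent.

\begin{thm}\label{mult}
If $T$ has positive Krengel entropy, then the absolutely continuous part
of $U$ has infinite multiplicity $\lambda$-almost everywhere.
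\end{thm}

\begin{proof}
Fix $0<c<1$, put $\ve=c/60$, and let $C$ be the constant of
Lemma~\ref{shapes}. Let $b$ be any integer with $b^{c/4}>18C$. Choose
$A$ with $\mu(A)$ so small that $h(T_A)\ge\log b$, and let
$A_1,\ldots,A_b$ be a partition of $A$ given by Sinai's theorem.

Let $K$ be a kernel on $G=\Z\times\{1,\ldots,b\}$ that is translation
invariant, has zero diagonal, and vanishes when the two times are
sufficiently far apart. We claim that
\begin{equation}\label{white}
\kappa:=\frac1{\mu(A)}\sum_{t,i,j}
K\big((0,i),(t,j)\big)\,\mu(A_i\cap T^{-t}A_j)\le c.
\end{equation}
For $x\in A$ let $Y_M(x)$ be the pattern formed by the first $M$ pairs
$(t,i)$ with $t\ge0$ and $T^tx\in A_i$. Up to a bounded error,
$K(Y_M(x),Y_M(x))$ is an ergodic sum for $T_A$ of a bounded function of
mean $\kappa$. Suppose $\kappa>c$. Then for large $M$ we have
$K(Y_M(x),Y_M(x))\ge cM$ on a set of $\mu_A$-measure at least $1/2$. By
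independence, the points of this set produce at least $b^M/2$ words.

For such a point, Lemma~\ref{split} partitions $Y_M(x)$ into
$\ve$-clusters with $\sum_SK(S,S)\ge cM/2$. As $K(S,S)\le|S|$, and
$K(S,S)=0$ for a singleton, at least $cM/2$ points belong to clusters of
size two or more. So the number $n$ of clusters is at most $(1-c/4)M$.
Translate each cluster so that its first time is $0$. By
Lemma~\ref{shapes} there are then at most $bC^k$ possibilities for a
cluster of size $k$, and hence at most $2^Mb^nC^M$ possible $n$-tuples.
The Sliding Lemma gives
$$
b^M/2\le M(18C)^Mb^{(1-c/4)M},
$$
which is false for large $M$. This proves (\ref{white}).

The functions $f_i=1_{A_i}/\sqrt{\mu(A_i)}$ are orthonormal. Let
$\sigma=(\sigma_{ij})$ be their matrix spectral measure, so that
$\langle U^tf_j,f_i\rangle=\int z^t\,d\sigma_{ij}$. Let
$\Phi(z)=\sum_t\Phi_tz^t$ be a trigonometric polynomial whose values on
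the circle are Hermitian $b\times b$ matrices of norm at most $1$. The
matrix on $G$ whose entry at $((s,i),(s+t,j))$ is $\Phi_t(i,j)$ is
Hermitian of norm at most $1$. Taking its real part, deleting the
diagonal and dividing by $2$, we obtain a kernel to which (\ref{white})
applies. The result is
\begin{equation}\label{dual}
\sum_{i,j}\int\Phi(z)(i,j)\,d(\sigma_{ij}-\delta_{ij}\lambda)\le2cb.
\end{equation}
Every Borel function with values in the Hermitian contractions is a
limit in $L^1(\lambda+\operatorname{tr}\sigma)$ of continuous ones, and
hence of Fej\'er means of these. So (\ref{dual}) holds for such Borel
functions.

Write $\sigma=\rho\lambda+\sigma_s$ with $\sigma_s$ singular. Take
$\Phi=0$ on a $\lambda$-null set carrying $\sigma_s$, and elsewhere let
$-\Phi(z)$ be the transpose of the orthogonal projection onto
$\ker\rho(z)$. Then (\ref{dual}) reads
$$
\int\dim\ker\rho(z)\,d\lambda(z)\le2cb.
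$$
So $\rho(z)$ has rank at least $b/2$ outside a set of measure $4c$. In
the direct integral decomposition of the absolutely continuous part of
$U$, $\rho(z)$ is a Gram matrix of vectors in the fiber over $z$, so the
multiplicity at $z$ is at least this rank. Since $c$ is arbitrary and
$b$ is arbitrarily large, the theorem follows.
\end{proof}

We turn to the singular part. Here it is not enough to save a fraction
of the entropy. We will reconstruct each cluster from a sparse sample of
its points.

\begin{lem}\label{zero}
Let $f:X\to\R^d$ have coordinates in $L^2(\mu)$ with singular spectral
measures. Let $\alpha:\R^d\to\{0,1,\ldots,b\}$ be a Borel function that
vanishes near the origin, let $D$ be its set of discontinuities, and
assume $\mu(f^{-1}D)=0$. If $A=\{x:\alpha(f(x))\ne0\}$ has positive
measure, then the partition of $A$ defined by $\alpha\circ f$ has zero
entropy for $T_A$.
\end{lem}

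\begin{proof}
The measure of $A$ is finite, and we scale $\mu$ so that $\mu(A)=1$. Fix
$0<\gamma<1/7$. We choose the remaining parameters in the following
order.

The set $D$ is closed and does not contain the origin. So there is
$\eta>0$ such that $\alpha(y)=0$ for $|y|\le\eta$ and the set
$X_\eta=\{x:\operatorname{dist}(f(x),D)\le2\eta\}$ has measure less than
$\gamma$. For $x\notin X_\eta$, $\alpha$ is constant on the closed ball
of radius $2\eta$ about $f(x)$. Take $0<\delta<1$ with
$18\delta^2\le\gamma\eta^2$. Take a set $A'\supset A$ of finite measure
$\beta$ and a simple function $g:X\to\R^d$, vanishing off $A'$, with
$\|f-g\|_2\le\delta$. Let $V$ be the set of values of $g$ on $A'$, and
put
$$
\Lambda=1+\sum_{v\in V}|v|^2,\qquad
\ve=\frac{\delta^2}{30\beta\Lambda}.
$$
Choose an integer $m\ge m_0(\ve)$ with
\begin{equation}\label{mlarge}
\frac{4\beta}{m}\log(em|V|)+\frac{200\beta}{\sqrt m}\le\gamma .
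\end{equation}
The sum $\sigma$ of the spectral measures of the coordinates of $f$ is
symmetric and singular. Hence there is a real, even, finitely supported
sequence $p$ on $\Z$ whose Fourier transform satisfies
$$
0\le\hat p\le1,\qquad\int(1-\hat p)\,d\sigma\le\delta^2,\qquad
\|p\|_2^2\le\frac{\delta^2}{4m\beta\Lambda}.
$$
(Take a Fej\'er mean of a continuous even function that equals $1$ on a
compact null set carrying most of $\sigma$ and vanishes off a small
neighborhood of it.) The operator $P=\sum_tp(t)U^t$ satisfies
$0\le P\le I$. By the triangle inequality for the seminorm of $I-P$, we
have $\langle(I-P)g,g\rangle\le4\delta^2$.

For $x\in A$ let $\tau$ be its $M$th return time to $A$, and consider
the patterns
\begin{align*}
Z&=\{(t,\alpha(f(T^tx))):0\le t<\tau,\ T^tx\in A\},\\
Y&=\{(t,g(T^tx)):0\le t<\tau,\ T^tx\in A'\}.
\end{align*}
We must count the words of the patterns $Z$, which have $M$ points. For
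$S\subset Y$ let $g_S:\Z\to\R^d$ take the value $v$ at $t$ if
$(t,v)\in S$, and vanish at all other times. By the ratio ergodic
theorem, for large $M$ the following hold on a subset of $A$ of measure
at least $1/2$:

\smallskip
i) $|Y|\le2\beta M$ and
$\|g_Y\|^2-\langle p*g_Y,g_Y\rangle\le5\delta^2M$;

ii) among the times $0\le t<\tau$, at most $2\gamma M$ have
$T^tx\in X_\eta$, and at most $2\delta^2\eta^{-2}M$ have
$|f(T^tx)-g(T^tx)|>\eta$.
\smallskip

\noindent We consider only such $x$.

The formula $K((t,v),(t',v'))=p(t-t')\langle v,v'\rangle/\Lambda$
defines a translation invariant kernel on $\Z\times V$, and
$\Lambda K(S,S)=\langle p*g_S,g_S\rangle$. Partition $Y$ into
$\ve$-clusters $S$ by Lemma~\ref{split}. Since
$(1-\hat p)^2\le1-\hat p$,
$$
\sum_S\|g_S-p*g_S\|^2\le
\sum_S\big(\|g_S\|^2-\langle p*g_S,g_S\rangle\big)
\le5\delta^2M+30\ve\Lambda|Y|\le7\delta^2M.
$$
If $F\subset S$ includes each point independently with probability
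$1/m$, then $mp*g_F$ has mean $p*g_S$, and its expected squared distance
from the mean is at most $m\|p\|_2^2\|g_S\|^2$. By Markov's inequality we
can fix $F_S\subset S$ so that, with $u_S=mp*g_{F_S}$,
$$
|F_S|\le2|S|/m,\qquad\|u_S-p*g_S\|^2\le2m\|p\|_2^2\|g_S\|^2 .
$$
As $\|g_Y\|^2\le2\beta\Lambda M$, we obtain
$\sum_S\|u_S-g_S\|^2\le16\delta^2M$.

Let $Z_S$ be the part of $Z$ that occurs at the times of $S$; these sets
partition $Z$. Let
$$
Z'_S=\{(t,\alpha(u_S(t))):\alpha(u_S(t))\ne0\},
$$
a finite set determined by $F_S$. The sets $Z_S$ and $Z_S'$ agree at
time $t$ unless $|u_S(t)-g_S(t)|>\eta$, or $t$ is a time of $S$ that is
counted in ii). Therefore
\begin{equation}\label{errors}
\sum_S|Z_S\bigtriangleup Z'_S|\le2(2\gamma+18\delta^2\eta^{-2})M
\le6\gamma M.
\end{equation}
Partition $Z$ into the nonempty sets $\theta_S=Z_S\cap Z_S'$ and at most
$6\gamma M$ further singletons. If $\theta_S$ is nonempty then so is
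$F_S$, and $|S|\ge m/2$. So there are at most $4\beta M/m\le\gamma M$
sets $\theta_S$, and the partition has $n\le7\gamma M$ members.

Translate each $\theta_S$ by the amount that moves the first point of
$S$ to time $0$, and move each further singleton to time $0$. For a
given $n$, we count the resulting $n$-tuples, listed in any order. There
are at most $2^nb^{6\gamma M}$ ways to say which entries are the further
singletons and to give their letters. By (\ref{binom}) applied to their
partial sums, there are at most $(em)^{4\beta M/m}$ choices for the
sequence of sizes $|S|$, and there are at most $|V|^{4\beta M/m}$ choices
for the first points of these clusters. By Lemma~\ref{shapes}, there are
then at most $\exp(200\beta M/\sqrt m)$ choices for the sets $F_S$. By
(\ref{mlarge}), the product of the last three numbers is at most
$e^{\gamma M}$. The sets $Z_S'$ are now known. By (\ref{errors}) they
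have at most $2M$ points in all, and the sets $\theta_S$ are obtained by
deleting at most $6\gamma M$ of them, which can be done in at most
$\gamma^{-6\gamma M}$ ways.

The Sliding Lemma contributes a factor
$(3M/n)^{2n}\le\gamma^{-14\gamma M}$. Summing over $n$, the number of
words is at most $Me^{c(\gamma)M}$, where
$$
c(\gamma)=6\gamma(1+\log b)+20\gamma\log(1/\gamma).
$$
By the Shannon--McMillan--Breiman theorem the entropy is at most
$c(\gamma)$, which tends to $0$ with $\gamma$.
\end{proof}

\begin{thm}\label{sing}
If $L^2(\mu)$ contains nonzero functions with singular spectral measure,
then the $\sigma$-algebra $\cF$ generated by all of them is a factor of
zero Krengel entropy.
\end{thm}

\begin{proof}
These functions form a closed subspace that is invariant under $U$,
$U^{-1}$ and complex conjugation. Thus $\cF$ is invariant, and it is
generated by a dense sequence $f_1\neq0,f_2,\ldots$ of real members of
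the subspace. Choose $s_0>0$ so that $A=\{|f_1|>s_0\}$ has positive
measure and $\{|f_1|=s_0\}$ is null. The iterates of $A$ cover $X$, so
$\cF$ is $\sigma$-finite. The restriction of $\cF$ to $A$ is generated by
countably many sets $A\cap\{f_j>s\}$ with $\{f_j=s\}$ null. Any finite
number of these generate a partition of $A$ of the kind in
Lemma~\ref{zero}. So $T_A$ has zero entropy on this restriction.
\end{proof}

Combining the two theorems gives the following.

\begin{thm}\label{cpe}
If $T$ has completely positive entropy, then it has countable Lebesgue
spectrum on all of $L^2(\mu)$.
\end{thm}

\section{A Deterministic \boldmath$T$\unboldmath\ of Positive Entropy}

In this section we construct the example by independent cutting and
stacking. The spacers under each column will record its name so robustly
that the visits to any set of finite measure reveal it. Writing a name
into distant parts of an orbit is an old device (compare \cite{ow}); the
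point here is that one code serves for all sets at once.

Stage $0$ consists of two columns, named $0$ and $1$, each a single
interval of length $1/2$. Put $W_0=\{0,1\}$ and $Q_0=h_0=1$. Suppose that
stage $n-1$ consists of columns of equal width, named by the elements of
$W_{n-1}$, each of height $h_{n-1}$ or $h_{n-1}+1$. Given an integer
$q_n\ge32$, to be chosen below, put
$$
W_n=W_{n-1}^{q_n},\quad Q_n=q_nQ_{n-1},\quad
H_n=q_n(h_{n-1}+1),\quad h_n=20H_n2^{|W_n|+1}.
$$
Cut the column named $u\in W_{n-1}$ into subcolumns of equal width, one
for each occurrence of the letter $u$ in a word of $W_n$. For each
$w\in W_n$, stack the $q_n$ subcolumns that belong to $w$, in the order
of its letters. This is the {\bf core} of the column named $w$; its
height is at most $H_n$. Fix a bijection $i:W_n\to\{1,\ldots,|W_n|\}$ and
put $20H_n2^{i(w)}$ spacers under the core. Then put spacers on top to
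bring the height to $h_n$, except for one word, whose column is brought
to height $h_n+1$.

Let $X_n$ be the union of the columns of stage $n$, so that $X_{n-1}$ is
the union of their cores. The {\bf base} of stage $n$, the union of the
bottom levels, has measure $1/Q_n$. The levels are intervals whose
lengths tend to $0$, and $\mu(X_n)\ge h_n/Q_n\ge80\mu(X_{n-1})$. This
defines an invertible measure preserving transformation $T$ of
$X=\bigcup_nX_n=[0,\infty)$.

For $j<n$, a column of stage $n$ contains $Q_n/Q_j$ copies of columns of
stage $j$, which we call {\bf $j$-blocks}. If $x$ is chosen at random
from a level of stage $j$, then the position of its $j$-block in its
column of stage $n$ is uniformly distributed, and the names of the other
$j$-blocks are independent and uniformly distributed in $W_j$. Letting
$n\to\infty$, we see that the successive $j$-blocks visited by an orbit
have independent uniform names.

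In particular, the names $0,1$ form a fair coin tossing process under
$T_{X_0}$. The level of stage $n$ that contains a point of $X_0$ is
determined by this process and by a position that advances periodically
modulo $Q_n$. Hence $h(T_{X_0})=\log2$, while $\mu(X_0)=1$.

\begin{lem}\label{pwm}
The numbers $q_n$ can be chosen so that $q_n\to\infty$ and $T$ is power
weakly mixing.
\end{lem}

\begin{proof}
Put $q_1=32$, and suppose that stage $n\ge1$ has been built. Whatever
the later choices, the levels of stage $n$ visited by the induced
transformation $T_n=T_{X_n}$ form the same stationary Markov chain: it
moves up each column, and from the top it goes to the bottom of a
uniformly chosen column. This finite chain is irreducible, and it is
aperiodic because both heights $h_n$ and $h_n+1$ occur. So every product
of nonzero powers of its shift is ergodic.

Consider the tuples of nonzero integers $(k_1,\ldots,k_r)$ with $r\le n$
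and all $|k_i|\le n$. Write $\nu=\mu^r$,
$R=T^{k_1}\times\cdots\times T^{k_r}$ and
$R_n=T_n^{k_1}\times\cdots\times T_n^{k_r}$. A rectangle of stage $n$ is
a product of $r$ levels of that stage; all of them have the same
measure. By the mean ergodic theorem there is $N$, depending only on the
chain, such that for all these tuples and all such rectangles $I,J$,
$$
\Big\|\frac1N\sum_{t=0}^{N-1}\big(1_{R_n^tI}-1_{R_n^tJ}\big)\Big\|_{1}
\le\frac{\nu(I)}4 .
$$
Let $q_{n+1}=32n^2N$. We have $R^ty=R_n^ty$ for $0\le t<N$ unless some
coordinate of $y$ lies in one of the first or last $nN$ $n$-blocks of its
core of stage $n+1$. The exceptional points form a fraction at most
$2n^2N/q_{n+1}=1/16$ of any rectangle. So the inequality holds for $R$,
with $\nu(I)/2$ on the right.

Now fix a tuple and let $E$ be $R$-invariant. For all large $n$, it
follows that $|\nu(E\cap I)-\nu(E\cap J)|\le\nu(I)/2$ for all rectangles
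$I,J$ of stage $n$. If $E$ and its complement both had positive measure,
then for large $n$ some $I$ would be more than $3/4$ full of $E$, and
some $J$ more than $3/4$ full of its complement. This is a
contradiction, so $R$ is ergodic.
\end{proof}

We fix this choice of the $q_n$. Let $B$ be any set with
$0<\beta=\mu(B)<\infty$, and let
$$
\pi(x)=\big(1_B(T^tx)\big)_{t<0}
$$
be the record of the past visits of $x$ to $B$. For $x\in X_n$ let
$w_n(x)$ be the name of its column of stage $n$.

\begin{lem}\label{read}{\bf (Reading Lemma)}
There are measurable functions $\phi_n$ such that the sets
$G_n=\{x\in X_{n-1}:\phi_n(\pi(x))=w_n(x)\}$ satisfy
$\mu(X_j\setminus G_n)\to0$ for every $j$.
\end{lem}

\begin{proof}
A {\bf passage} is a segment of an orbit that runs from the bottom to
the top of a column of stage $n$. Call it {\bf regular} if it visits $B$
more than $\beta Q_n/2$ times in the core and fewer than $\beta Q_n/4$
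times outside the core.

A passage that starts at a random point of the base is regular with
probability tending to $1$. Indeed, the expected number of visits to a
set $E$ is $Q_n\mu(E\cap X_n)$. So the expected number of visits to $B$
outside the core is $o(Q_n)$. For the core, approximate $B$ by a union
$B_0$ of levels of a fixed stage $l$. The number of visits to $B_0$ is a
sum of $Q_n/Q_l$ independent, identically distributed bounded variables,
with total mean $Q_n\mu(B_0)$, so the law of large numbers applies to
it. The visits to $B\bigtriangleup B_0$ are controlled by Markov's
inequality.

A passage contains at most $(h_j+1)Q_n/Q_j$ points of $X_j$, and the
first return map to the base preserves measure. Hence, for $x\in X_j$
outside a set whose measure tends to $0$, the passage through $x$ and
the preceding passage are both regular. We may also assume that they lie
in the same core of stage $n+1$ and that their names $w=w_n(x)$ and $w'$
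differ, since these conditions fail with probability at most $1/q_{n+1}$
and $1/|W_n|$.

For such an $x$, the present core was entered at a time in $(-H_n,0]$.
So the preceding core was entered at a time $-\ell$ with
$$
0\le\ell-h_n-20H_n\big(2^{i(w)}-2^{i(w')}\big)\le H_n .
$$
Let $t$ be the largest integer $t\le-2H_n$ such that the orbit visits
$B$ more than $\beta Q_n/2$ times during $[t,t+H_n)$. It is a function of
$\pi(x)$. The integer $-\ell$ has this property. An interval that lies
between the two cores does not, by regularity. Therefore
$-\ell\le t<-\ell+H_n$. Thus $t$ determines the nonzero integer
$2^{i(w)}-2^{i(w')}$, and this integer determines $i(w)$, hence $w$.
\end{proof}

\begin{thm}\label{example}
The transformation $T$ is power weakly mixing and has Krengel entropy
$\log2$. For every set $B$ of finite positive measure, each of the
families $\{T^tB:t\ge1\}$ and $\{T^{-t}B:t\ge1\}$ generates the Borel
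sets modulo null sets. Consequently $T$ and $T^{-1}$ have zero Parry
entropy, $T$ has no proper factors, and $T$ has completely positive
entropy and countable Lebesgue spectrum.
\end{thm}

\begin{proof}
The first sentence has been proved. To show that the sets $T^tB$,
$t\ge1$, generate, it suffices to show that $\pi$ is one-to-one on a set
of full measure.

Fix $j$ with $\mu(B\setminus X_j)<\beta/10$, and put
$c=\beta Q_j/(32(h_j+1))$. By the Reading Lemma there is $l>j$ such that
$|W_l|^c\ge8$ and the set $B'=B\cap X_j\cap G_l$ has measure greater than
$4\beta/5$.

For $n>l$ we regard $w\in W_n$ as a word of length $L_n=Q_n/Q_l$ over the
alphabet $W_l$. Call it {\bf repetitive} if, for some $m\ge cL_n$, there
are positions $a_1<\cdots<a_m$ and $b_1<\cdots<b_m$ such that, for every
$i$, we have $a_i<b_i$ and the letters at $a_i$ and $b_i$ are equal. There
are at most $4^{L_n}$ choices of positions. Revealing the letters of a
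random word from left to right, we see that each choice succeeds with
probability $|W_l|^{-m}$. So the proportion of repetitive words is at
most $2^{-L_n}$.

Say that $x\in X_{n-1}$ is {\bf high} at stage $n$ if at least $q_n/4$
$(n-1)$-blocks lie below its own in its core of stage $n$. On each fixed
$X_{j'}$ these events, for $n>j'$, are independent and have probability
at least $2/3$. By the Reading Lemma, the Borel--Cantelli lemma and the
law of large numbers, there is an infinite set $\mathcal N$ of stages
such that almost every $x$ has the following properties:

\smallskip
i) for all large $n\in\mathcal N$, $x\in G_n$ and $w_n(x)$ is not
repetitive;

ii) $x$ is high at a set of stages of lower density at least $2/3$ in
$\mathcal N$.
\smallskip

\noindent By the ratio ergodic theorem, almost every $x$ also satisfies:

\smallskip
iii) the backward orbit of $x$ visits $B$ infinitely often but with
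frequency zero, and its visits to $B'$, $B$ and $X_0$ are asymptotically
in the ratio $\mu(B'):\beta:1$.
\smallskip

Let $x$ and $x'$ have these properties, with $\pi(x)=\pi(x')$. For
infinitely many $n\in\mathcal N$, both points are high and both lie in
$G_n$. They then lie in the same column of stage $n$, whose name $w$ is
not repetitive. Let $s_n$ be the number of levels by which $x'$ is above
$x$. We claim that $|s_n|\le H_l$ for all large such $n$.

Otherwise, by symmetry, we may assume $s_n>H_l$. Consider the negative
times during which the orbit of $x$ remains in its present core; the
orbit of $x'$ remains in its core as well. Since $x$ is high, its orbit
visits $X_0$ at least $Q_n/4$ times during this period. By iii), for
large $n$ it visits $B$ at least $\beta Q_n/8$ times. The orbit of $x'$
visits $B$ at the same times, and for each of the two orbits more than
three quarters of these are visits to $B'$. So there are at least
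$\beta Q_n/16$ times $t$ in the period at which both $T^tx$ and $T^tx'$
belong to $B'$.

For such a time $t$, let $a(t)$ and $b(t)$ be the positions of the
$l$-blocks containing $T^tx$ and $T^tx'$. The two points lie in the cores
of these blocks and are more than $H_l$ levels apart, so $a(t)<b(t)$.
They belong to $G_l$ and have the same image under $\pi$, so the letters
of $w$ at $a(t)$ and $b(t)$ are equal. Both $a$ and $b$ are
nondecreasing, and each takes any one value at most
$d=(h_j+1)Q_l/Q_j$ times, since $B'\subset X_j$. Select the first of
these times, discard all those with the same value of $a$ or of $b$, and
repeat. This selects at least $\beta Q_n/(32d)=cL_n$ times along which
$a$ and $b$ are strictly increasing. So $w$ is repetitive, a
contradiction. The claim is proved.

Thus $s_n$ takes some value $s$ infinitely often. Then $T^sx$ and $x'$
lie in a common level at infinitely many stages, and so $x'=T^sx$. If
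$s\ne0$, the equality $\pi(T^sx)=\pi(x)$ makes the past visits of $x$ to
$B$ periodic, contrary to iii). Therefore $x=x'$.

The proof for the future visits is the same with time reversed. In the
Reading Lemma one uses the next passage and the least $t\ge H_n$ for
which $[t,t+H_n)$ contains more than $\beta Q_n/2$ visits. This $t$ is
within $2H_n$ of $h_n+20H_n(2^{i(w')}-2^{i(w)})$, where $w'$ is now the
next name, so it again determines $w$. In the definition of high one
counts the blocks above $x$.

Finally, let $\cF$ be a $\sigma$-finite sub-$\sigma$-algebra with
$T^{-1}\cF\subset\cF$ or $T\cF\subset\cF$. It contains a set $B$ of
finite positive measure, and with it one of the two generating families.
So $\cF$ is the whole Borel $\sigma$-algebra, and
$H(\cF\mid T^{\pm1}\cF)=0$. This shows that both Parry entropies vanish
and that the only factor of $T$ is $T$ itself. Hence $T$ has completely
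positive entropy, and Theorem~\ref{cpe} applies.
\end{proof}

\noindent{\bf Remark.} 1. Multiplying $\mu$ by a constant gives examples
with any finite positive Krengel entropy. Together with \cite{jr},
Theorem~\ref{example} shows that no two of the Krengel, Parry and Poisson
entropies coincide in general.

2. By Theorem~\ref{mult}, $T$ has zero Krengel entropy whenever its
spectrum is singular, or its Lebesgue multiplicity is finite on a set of
positive measure.

3. We have not decided whether Krengel entropy is always at most Poisson
entropy. Lemma~\ref{zero} treats processes that can be predicted
linearly, and the general inequality seems to require a version of
Lemma~\ref{container} for nonlinear prediction.

\end{document}
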